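# Synchronization or rotation: a nonlinear Kotani theorem and the reliability of integrate-and-fire neurons

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a twist family of monotone circle maps under arbitrary ergodic forcing. We prove that for almost every parameter, either orbits synchronize exponentially into finitely many clusters, or there is a square-integrable invariant density. No smoothness or continuity is assumed. For families $f_\omega+\lambda$, the second case gives an absolutely continuous conjugacy to rotations. We apply this to the leaky integrate-and-fire neuron with almost periodic or stationary input. For almost every bias at which the neuron keeps firing and the current sometimes falls below rheobase, spike trains converge exponentially to one of finitely many patterns. For Ornstein–Uhlenbeck and similar inputs there is only one pattern.

## 1. Introduction

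### Background

Kasprzak, Nawrocki and Signerska-Rynkowska [KNS] proved that a leaky integrate-and-fire neuron has a well-defined firing rate if its input is Stepanov almost periodic and stays uniformly above rheobase, the threshold for a constant current to cause firing. Jäger [J1] proved almost sure existence of the firing rate for bounded ergodic inputs. The authors of [KNS] present their result as a starting point for the harder problem of describing the spike trains themselves.

The central question about spike trains is *reliability*: does the input determine the spike times, or does the neuron remember its initial state forever? Mainen and Sejnowski [MS] found experimentally that fluctuating currents produce reproducible spike times. Brette and Guigon [BG] argued, by simulation and theoretical considerations, that this is a general property of aperiodically driven model neurons. For periodic input the question reduces to a single circle map [KHR, Br]. In general it concerns forced circle maps, for which the main known results are these.

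* **No forcing.** If $f$ is a $C^3$ diffeomorphism, then for almost every $\lambda$ the map $f+\lambda$ has a periodic orbit or is differentiably conjugate to a rotation (Tsujii [T], using the theorems of Herman [H] and Yoccoz). Almost every parameter has a periodic orbit for various piecewise smooth families with jumps or flat pieces [Ke, Bo, V], and for critical maps [Sw].
* **Projective maps, arbitrary forcing.** In a sufficiently smooth monotone family of $SL(2,\mathbb R)$-cocycles, almost every parameter has a positive Lyapunov exponent or is $L^2$-conjugate to rotations. This is Kotani theory [Ko, DS, AK]. Its proofs use linearity and complexify the parameter.
* **Nonlinear maps, special forcing.** Synchronization is well understood for independent random homeomorphisms [Mal]. For quasiperiodic forcing there are results in special parameter regimes [J2, KWYZ] and in the $C^0$-generic setting [WZJ].

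To my knowledge, no almost-every-parameter classification was known for general nonlinear forced maps, even for the quasiperiodically forced Arnold family. We prove one for arbitrary monotone maps and arbitrary ergodic forcing.

### Circle maps

Let $T$ be an invertible, ergodic, measure-preserving transformation of a standard Borel probability space $(\Omega,\mathbb P)$. Put $\mathbb T=\mathbb R/\mathbb Z$. A *monotone circle map* is a nondecreasing $f:\mathbb R\to\mathbb R$ with $f(x+1)=f(x)+1$.

A *twist family* consists of monotone circle maps $f_{\lambda,\omega}$, with $\lambda$ in an open interval $\Lambda$. We require that $f_{\lambda,\omega}(x)$ be jointly Borel, that $\mathbb E|f_{\lambda,\omega}(0)|<\infty$, and that
$$f_{\lambda+h,\omega}\ge f_{\lambda,\omega}+h\qquad(h>0).\tag{1}$$

We fill in jumps. Thus a *$\lambda$-orbit over $\omega$* is a real sequence $(x_n)_{n\in\mathbb Z}$ with
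$$f_{\lambda,T^n\omega}(x_n-)\le x_{n+1}\le f_{\lambda,T^n\omega}(x_n+).$$
For $n\in\mathbb Z$, let $F^n_{\lambda,\omega}(V)$ be the set of values $x_n$ of orbits with $x_0\in V$. The rotation number
$$\rho(\lambda)=\lim_{n\to\infty}\tfrac1n f_{\lambda,T^{n-1}\omega}\circ\dots\circ f_{\lambda,\omega}(0)$$
exists and is almost surely constant by Kingman's theorem. It is nondecreasing in $\lambda$.

**Theorem A.** *In every twist family, for Lebesgue almost every $\lambda$, exactly one of the following holds.*

**(S)** *For almost every $\omega$ there is a finite set $K_\omega\subset\mathbb T$ such that every compact interval $V$ whose projection misses $K_\omega$ satisfies*
$$\limsup_{n\to\infty}\tfrac1n\log\operatorname{diam}F^n_{\lambda,\omega}(V)<0.$$

**(R)** *There are probability densities $p_\omega$ on $\mathbb T$ with $\mathbb E\int p_\omega^2<\infty$ and $(f_{\lambda,\omega})_*(p_\omega\,dx)=p_{T\omega}\,dx$ almost surely.*

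**Theorem B.** *Let $f_{\lambda,\omega}=f_\omega+\lambda$, $\lambda\in\mathbb R$. For almost every $\lambda$ satisfying (R), the densities can be chosen so that $p_\omega>0$ almost everywhere and*
$$\rho'(\lambda)=\mathbb E\int p_\omega^2 .$$
*Then $H_\omega(x)=\int_0^xp_\omega$ is an absolutely continuous homeomorphism with absolutely continuous inverse, and $H_{T\omega}\circ f_{\lambda,\omega}\circ H_\omega^{-1}$ is a translation.*

**Corollary.** *Let $f_{\lambda,\omega}=f_\omega+\lambda$.*

1. *If with positive probability $f_\omega$ is not an absolutely continuous homeomorphism with absolutely continuous inverse, then (S) holds for almost every $\lambda$.*
2. *Unless almost every $f_\omega$ is a translation, (S) holds for a set of $\lambda$ of positive measure.*
3. *For any single monotone circle map $f$ and almost every $\lambda$, either $\rho(\lambda)$ is rational or $f+\lambda$ is conjugate to a rotation as in Theorem B.*

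### The neuron

Let $(\theta_t)$ be a measurable, ergodic, measure-preserving flow on $(\Omega,\mathbb P)$. Let $g\in L^1(\Omega)$ and $\sigma>0$. The neuron with bias $I$ is
$$\dot x=-\sigma x+g(\theta_t\omega)+I,\qquad x\text{ is reset to }0\text{ on reaching }1.$$
The reset times $t_1<t_2<\cdots$ form the spike train. The rheobase is $\sigma$.

This setting includes all Bohr and Stepanov almost periodic inputs, of any sign. For these, $\Omega$ is the hull of the input, a compact group with Haar measure.

Put
$$G_I(t)=\int_{-\infty}^te^{\sigma s}\bigl(g(\theta_s\omega)+I-\sigma\bigr)\,ds,$$
$$I_0=\inf\{I:\mathbb P(G_I(0)>0)>0\},\qquad I_1=\sigma-\operatorname{ess\,inf}g.$$
The neuron fires forever exactly when $I>I_0$ (see Section 7). We write $r(I)$ for its firing rate. If $g$ is nonconstant, then $I_0\le\sigma-\mathbb Eg<I_1$. The hypothesis of [KNS] corresponds to $I>I_1$.

Call $I$ **reliable** if almost surely there is a finite subset of $[0,1)$ such that any two initial voltages in the same component of its complement have spike trains satisfying
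$$\limsup_{k\to\infty}\tfrac1k\log|t_k-t'_k|<0.$$

Call $I$ **neutral** if there are almost everywhere positive probability densities $p_\omega$ on $[0,1)$, with $\mathbb E\int p_\omega^2<\infty$, such that for any two solutions the phase difference $\int_{x(t)}^{x'(t)}p_{\theta_t\omega}\bmod 1$ is constant in time.

**Theorem C.**

1. *Almost every $I\in(I_0,I_1)$ is reliable.*
2. *Almost every $I>I_1$ is either reliable, or neutral with $r'(I)=\mathbb E\int p_\omega^2$.*
3. *Suppose the law of the input path is quasi-invariant under addition of each function in $C_c^\infty(\mathbb R)$. Then for almost every $I\in\mathbb R$, almost surely, any two spike trains satisfy $|t_k-t'_{k+j}|\to0$ exponentially, for some integer $j$.*

By the Cameron–Martin theorem, part 3 covers every stationary Gaussian input with a spectral density bounded below by $c(1+\xi^2)^{-m}$, for some $c,m>0$. This includes the Ornstein–Uhlenbeck process. For these inputs and almost every bias, it proves the independence of initial conditions predicted in [BG].

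Exceptional parameters cannot be avoided in Theorem A, as Denjoy's examples and diffeomorphisms with singular invariant measure show. For almost periodic input, the conclusions hold for almost every element of the hull. We do not decide which alternative occurs at a given $I>I_1$.

### Method

Orbits with different parameters cross in only one direction, at a rate equal to the increment of $\rho$. We place the invariant measures for all parameters in the $(\lambda,x)$-plane. The crossing rate bounds the $L^2$ norms of oblique projections of the resulting planar measure. By Besicovitch's theorem, this measure splits into a part with $L^2$ fibres and a part carried by $C^1$ curves. Curves of positive slope consist of attracting points, and the others consist of repelling points.

All sets below are Borel, analytic or coanalytic, and hence measurable.

## 2. Crossings

Let $x$ be a $\lambda$-orbit and $x'$ a $(\lambda+h)$-orbit over the same $\omega$, with $h>0$. Applying (1) at a point between $x_n$ and $x'_n$ gives
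$$x'_n>x_n\ \Longrightarrow\ x'_{n+1}\ge x_{n+1}+h.\tag{2}$$
We also have $|x_{n+1}-x_n-f_{\lambda,T^n\omega}(0)|\le1$.

We discard the countably many discontinuity points of $\rho$. At every remaining parameter, (2) shows that almost surely all orbits satisfy $x_n/n\to\rho(\lambda)$.

Twist families have two symmetries.

* **Reflection.** The maps $x\mapsto-f_{-\lambda,\omega}(-x)$ form a twist family. This operation preserves slopes of curves in the $(\lambda,x)$-plane.
* **Time reversal.** Put $f^{-1}(z)=\inf\{x:f(x)\ge z\}$. The maps $y\mapsto\lambda-f^{-1}_{\lambda,T^{-1}\omega}(\lambda-y)$ form a twist family over $T^{-1}$, because $f_{\lambda+h}^{-1}(z+h)\le f_\lambda^{-1}(z)$. Its orbits are the sequences $\lambda-x_{-n}$. This operation changes slope $u$ to $1-u$.

A *stationary $\lambda$-orbit* is a probability law for a pair $(\omega,x)$, where $\omega$ has law $\mathbb P$ and $x$ is a $\lambda$-orbit over $\omega$ modulo integer translation. The law must be invariant under $(\omega,(x_n))\mapsto(T\omega,(x_{n+1}))$. The ergodic theorem then gives $\mathbb E(x_1-x_0)=\rho(\lambda)$.

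The next lemma is a version, for monotone maps, of the increment formula of Duarte, Gorodetski and Kleptsyn [DGK].

**Lemma 1.** *Let $x,x'$ be stationary orbits with parameters $\lambda$ and $\lambda'=\lambda+h>\lambda$, conditionally independent given $\omega$. Let $N_n$ count the integers $j$ with $x'_n-j\le x_n$ and $x'_{n+1}-j>x_{n+1}$. Then $\mathbb EN_n=\rho(\lambda')-\rho(\lambda)$, and*
$$\Pr\bigl(x'_0-x_0\in(0,h)+\mathbb Z\bigr)\le\rho(\lambda')-\rho(\lambda).\tag{3}$$

*Proof.* Put $d_n=x'_n-x_n$. By (2), the set of integers $j<d_n$ increases with $n$, so $N_n=\lceil d_{n+1}\rceil-\lceil d_n\rceil$. The sequence $\lceil d_n\rceil-d_n$ is bounded and stationary. Hence $\mathbb EN_n=\mathbb E(d_{n+1}-d_n)=\rho(\lambda')-\rho(\lambda)$.

If $0<d_0-j<h$, then (2) forces $d_{-1}\le j$, so $N_{-1}\ge1$. This gives (3). ∎

## 3. Invariant measures in the $(\lambda,x)$-plane

In Sections 3 and 4 we fix a compact interval $J_0\subset\Lambda$ of length at most $1$, a Borel set $Y\subset J_0$, and a Borel family $(\mathbf Q_\lambda)_{\lambda\in Y}$ of stationary $\lambda$-orbits. Let $\mu_{\lambda,\omega}$ be the conditional law of $x_0\bmod1$ given $\omega$. Define
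$$\Gamma_\omega=\int_Y\delta_\lambda\otimes\mu_{\lambda,\omega}\,d\lambda,\qquad
\Theta_\omega(z)=\limsup_{r\to0}\frac{\Gamma_\omega(B(z,r))}{r}.$$
Here $B(z,r)$ is the square in $\mathbb R\times\mathbb T$ with centre $z$ and side $2r$. Note that $\Gamma_\omega(B(z,r))\le2r$.

Put $\pi_s(\lambda,x)=x-s\lambda$. For a measure $\nu$ on $\mathbb T$, let $\|\nu\|_2$ be the $L^2$ norm of its density, or $\infty$ if it has none. This norm is weakly lower semicontinuous.

The following estimate adapts the energy method for projections of Kaufman and Mattila [Mat, Ch. 9].

**Lemma 2.** *Let $J=[\alpha,\beta]\subset J_0$. Let $\Gamma'_\omega\le\Gamma_\omega$ be a measurable family of measures carried by $J\times\mathbb T$. Then*
$$\mathbb E\int_{1/3}^{2/3}\|(\pi_s)_*\Gamma'_\omega\|_2^2\,ds\le4|J|\bigl(\rho(\beta)-\rho(\alpha)\bigr)+3\,\mathbb E\int\Theta_\omega\,d\Gamma'_\omega.$$

*Proof.* Convolving with $\delta^{-1}1_{[0,\delta]}$ shows that
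$$\|\nu\|_2^2\le\liminf_{\delta\to0}\delta^{-1}(\nu\times\nu)\{\operatorname{dist}(y,y')<\delta\}.$$
By Fatou's lemma it suffices to bound, as $\delta\to0$,
$$\mathbb E\iint\delta^{-1}\bigl|\{s\in[\tfrac13,\tfrac23]:\operatorname{dist}(\pi_sz,\pi_sz')<\delta\}\bigr|\,d\Gamma'_\omega(z)\,d\Gamma'_\omega(z').$$
Write $z=(\lambda,x)$ and $z'=(\lambda+h,x')$.

Suppose $h\ge3\delta$. The set of $s$ has length at most $2\delta/h$, and it is empty unless $x'-x\in(0,h)+\mathbb Z$. By (3) and symmetry, the pairs with $|h|\ge3\delta$ contribute at most
$$4\iint_{\alpha<\lambda<\lambda'<\beta}\frac{\rho(\lambda')-\rho(\lambda)}{\lambda'-\lambda}\,d\lambda\,d\lambda'
=4\int_{(\alpha,\beta)}\left(\int_0^{t-\alpha}\!\!\int_0^{\beta-t}\frac{du\,dv}{u+v}\right)d\rho(t).$$
Since $u+v\ge2\sqrt{uv}$, the inner integral is at most $2\sqrt{(t-\alpha)(\beta-t)}\le|J|$.

If $|h|<3\delta$, the set of $s$ is empty unless $z'\in B(z,3\delta)$. These pairs contribute at most
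$$\mathbb E\int\delta^{-1}\Gamma_\omega(B(z,3\delta))\,d\Gamma'_\omega(z).$$
The integrand is at most $6$ and has upper limit $3\Theta_\omega(z)$. The reverse Fatou lemma finishes the proof. ∎

Call $(\lambda,a)$ *regular with slope $u$* for $\Gamma_\omega$ if there is a $C^1$ function $\gamma$, defined near $\lambda$, such that:

* $\gamma(\lambda)=a$ and $\gamma'(\lambda)=u$;
* the restriction of $\Gamma_\omega$ to the graph of $\gamma$ projects to a measure $m(\lambda')\,d\lambda'$, where $\lambda$ is a Lebesgue point of $m$ and $m(\lambda)>0$.

Let $\mu^0_{\lambda,\omega}$ be the restriction of $\mu_{\lambda,\omega}$ to $\{x:\Theta_\omega(\lambda,x)=0\}$.

**Proposition 3.**

(a) *For almost every $\lambda\in Y$, $\ \mathbb E\|\mu^0_{\lambda,\omega}\|_2^2\le12\rho'(\lambda)<\infty$.*

(b) *For almost every $\omega$, $\Gamma_\omega$-almost every point with $\Theta_\omega>0$ is regular.*

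*Proof.* (a) Take $J=[\lambda-\varepsilon,\lambda+\varepsilon]$, and let $\Gamma'_\omega$ be the restriction of $\Gamma_\omega$ to $(J\times\mathbb T)\cap\{\Theta_\omega=0\}$. The last term in Lemma 2 vanishes.

Apply Lebesgue's differentiation theorem to the Fourier coefficients of $\mu^0_{\lambda,\omega}$. For almost every $(\lambda,\omega)$ and all $s$, the measure $|J|^{-1}(\pi_s)_*\Gamma'_\omega$ converges weakly to a rotation of $\mu^0_{\lambda,\omega}$ as $\varepsilon\to0$. Divide the inequality of Lemma 2 by $|J|^2$ and use Fatou's lemma.

(b) Apply Lemma 2 with $\Gamma'=\Gamma$. For almost every $\omega$, the measure $(\pi_s)_*\Gamma_\omega$ is absolutely continuous for almost every $s\in[\frac13,\frac23]$. Fix such an $\omega$, and regard $\Gamma_\omega$ as a planar measure by cutting $\mathbb T$ at $0$.

We use three standard facts about length measure $\mathcal H^1$ [Mat, Theorems 6.9, 15.6, 15.21, 18.1].

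* For $t>0$, the set $\{\Theta_\omega>t\}$ has finite length.
* A Borel set of finite length is the union of a purely unrectifiable set and a set covered, up to zero length, by countably many $C^1$ curves.
* A purely unrectifiable set of finite length has null projection in almost every direction (Besicovitch).

By the third fact, the purely unrectifiable part of $\{\Theta_\omega>t\}$ is $\Gamma_\omega$-null.

Also, $\Gamma_\omega$ gives no mass to a set whose projection on the $\lambda$-axis is null. This applies to sets of zero length. By Sard's theorem, it applies as well to the points of a $C^1$ curve with vertical tangent. Hence $\{\Theta_\omega>0\}$ is covered, up to a $\Gamma_\omega$-null set, by countably many $C^1$ graphs over the $\lambda$-axis. Lebesgue's differentiation theorem on each graph gives regularity. ∎

## 4. Regular points attract or repel

Let $U^\pm_{\lambda,\omega}\subset\mathbb T$ be the open set of points having a neighbourhood $V$ in $\mathbb R$ with
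$$\limsup_{n\to\infty}\tfrac1n\log\operatorname{diam}F^{\pm n}_{\lambda,\omega}(V)<0.$$

**Proposition 4.** *For almost every $\lambda\in Y$ and $\mathbf Q_\lambda$-almost every $(\omega,a)$, if $(\lambda,a_0)$ is regular for $\Gamma_\omega$, then $a_0\in U^+_{\lambda,\omega}\cup U^-_{\lambda,\omega}$.*

*Proof.* We show that positive slope implies $a_0\in U^+$. Time reversal then shows that slope $u\le0$ implies $a_0\in U^-$.

By reflection, it suffices to treat the right side of $a_0$. That is, we find $x_0>a_0$ whose maximal forward orbit, $x_{n+1}=f_{\lambda,T^n\omega}(x_n+)$, approaches $a_n$ exponentially. This orbit bounds from above every orbit starting at or below $x_0$.

**Step 1: good times.** Lift $\Gamma_\omega$ periodically to $\mathbb R^2$. Call time $n$ *$k$-good* if, for all $0<d<1/k$,
$$\Gamma_{T^n\omega}\{(\lambda+h,a_n+y):0<h<kd,\ d<y<d+h\}\ge d/k.\tag{4}$$

Suppose $(\lambda,a_0)$ is regular with slope $u>0$. Choose $1/u<\alpha<\beta$ with $(u-1)\beta<1$. For small $d$, the part of the graph of $\gamma$ over $\alpha d<h<\beta d$ satisfies $d<y<d+h$. Its mass is $(m(\lambda)(\beta-\alpha)+o(1))d$. So time $0$ is $k$-good for some integer $k$.

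Fix this $k$, and let $\ell(n)$ count the $k$-good times in $[1,n]$. By the ergodic theorem, $\lim\ell(n)/n>0$ almost surely on the event that time $0$ is $k$-good.

**Step 2: few orbits with nearby parameters cross $a$.** Let $M$ be the following measure on pairs $(h,c)$. The coordinate $h>0$ has Lebesgue measure restricted to $\lambda+h\in Y$. The orbit $c$ has the conditional law of $\mathbf Q_{\lambda+h}$ given $\omega$, with every integer translate counted. By stationarity, $(\lambda+h,c_n)$ is distributed according to the lift of $\Gamma_{T^n\omega}$, restricted to $h>0$.

Put
$$b_j(r)=M\{h<r,\ c_j\le a_j,\ c_{j+1}>a_{j+1}\}.$$
We may assume that $\rho$ is differentiable at $\lambda$. Lemma 1 then gives $\mathbb Eb_j(r)\le Cr^2$. Summing over dyadic $r$ shows that the stationary sequence $\sup_{r\le1}r^{-3/2}b_j(r)$ is integrable. By the ergodic theorem, almost surely there is $A<\infty$ with
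$$M\{h<r,\ c_0\le a_0,\ c_n>a_n\}\le Anr^{3/2}\qquad(n\ge1,\ r\le1).$$

Choose $0<\varepsilon<1/k$ with $Ak^{3/2}\varepsilon^{1/2}\le1/(2k)$. Subtracting the last bound from (4), we find that at every good time $n\ge1$, and for $0<d\le\varepsilon n^{-2}$,
$$M\{h<kd,\ c_0>a_0,\ d<c_n-a_n<d+h\}\ge\frac d{2k}.\tag{5}$$

**Step 3: contraction at good times.** Let $x$ be the maximal orbit from a rational $x_0>a_0$. Put
$$d_n=x_n-a_n\ge0,\qquad R_n=M\{c_0>a_0,\ c_n\le x_n\}.$$
By (2), the sets defining $R_n$ decrease with $n$. For $n\ge1$, (2) also gives $a_n+h\le c_n\le x_n$ on the $n$-th set. Hence $R_n\le d_n$ whenever $n\ge1$ and $d_n\le1$.

Let $n\ge1$ be good, and put $\varepsilon'=\varepsilon/(2k(k+1))$.

* Suppose $d_n>\varepsilon n^{-2}$. Use (5) with $d=\varepsilon n^{-2}/(k+1)$. The orbits counted there have $c_n<x_n$, so $R_n\ge\varepsilon'n^{-2}$.
* Suppose $0<d_n\le\varepsilon n^{-2}$. Use (5) with $d=d_n$. The orbits counted there have $x_n<c_n<x_n+h$, so $c_{n-1}\le x_{n-1}$ by (2). Thus $R_{n-1}-R_n\ge d_n/(2k)\ge R_n/(2k)$. These inequalities also hold when $d_n=0$.

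Put $\kappa=(1+1/(2k))^{-1}$. We have shown that at a good time,
$$R_{n-1}<\varepsilon'n^{-2}\quad\Longrightarrow\quad R_n\le\kappa R_{n-1}\ \text{ and }\ d_n\le2kR_{n-1}.$$
Now $R_0\to0$ as $x_0\downarrow a_0$, and $\ell(n)$ grows linearly. We can therefore choose $x_0$ so that $R_0\kappa^{\ell(n-1)}<\varepsilon'n^{-2}$ for all $n\ge1$. Induction gives $R_n\le R_0\kappa^{\ell(n)}$, and so
$$d_n\le2kR_0\kappa^{\ell(n)-1}\qquad\text{at good times }n\ge1.\tag{6}$$

**Step 4: all times.** For rational $x_0$, let $X_n(\lambda')$ be the maximal $\lambda'$-orbit from $x_0$. It is nondecreasing in $\lambda'$. Almost surely, its total increase over any compact subinterval of $\Lambda$ is $O(n)$.

Fix a small $\delta_0>0$, and apply the weak-type maximal inequality to the measure $dX_n$. It shows that the estimate
$$X_n(\lambda)-X_n(\lambda-\delta)\le n^3\delta\qquad\text{for all }0<\delta<\delta_0\tag{7}$$
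fails only for a set of $\lambda\in J_0$ of measure $O(n^{-2})$. By Borel–Cantelli and Fubini, we may assume that for each rational $x_0$, (7) holds for all large $n$.

For large $n$, let $j\le n$ be the last good time, and take $d_j<\delta<\delta_0$. By (1), $X_j(\lambda-\delta)\le x_j-\delta<a_j$. By (2), $X_n(\lambda-\delta)<a_n$. So (7) gives $d_n\le n^3\delta$, and hence $d_n\le n^3d_j$. Since $\ell(j)=\ell(n)$, (6) shows that $d_n\to0$ exponentially. ∎

## 5. Proof of Theorem A

Put $K^\pm_{\lambda,\omega}=\mathbb T\setminus U^\pm_{\lambda,\omega}$. A compact interval in $U^+$ is covered by finitely many overlapping open intervals that contract exponentially. It therefore has a neighbourhood that contracts exponentially. Thus (S) holds exactly when $K^+_{\lambda,\omega}$ is almost surely finite.

**Lemma 5.** *Fix $\lambda$. If $K^+_\omega$ is infinite with positive probability, there is a stationary $\lambda$-orbit with $x_0\in K^+_\omega\cap K^-_\omega$ almost surely.*

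*Proof.* Encode an orbit by the sequence
$$\bigl(x_n\bmod1,\ x_{n+1}-x_n-f_{\lambda,T^n\omega}(0)\bigr)_n$$
in the compact space $\mathcal O=(\mathbb T\times[-1,1])^{\mathbb Z}$. The orbits over each $\omega$ form a closed set.

We use the compactness of random probability measures [C] in the following form. Suppose probability measures on $\Omega\times\mathcal O$ have first marginals converging to $\mathbb P$ in total variation. Then a subsequence converges against all bounded measurable functions that are continuous in the second variable. The mass of a Borel set with open sections is lower semicontinuous under this convergence.

If $x\in K^+_\omega$, then $F^1_\omega(\{x\})$ meets $K^+_{T\omega}$. Otherwise this compact interval would have a contracting neighbourhood, which would contain the image of a neighbourhood of $x$. So each point of $K^+_\omega$ starts an orbit that stays in $K^+$ for all $n\ge0$. Taking the smallest admissible point at each step, forwards and backwards, makes this orbit measurable.

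On the event $\Omega_0$ that $K^+_\omega$ is infinite, measurably choose such orbits $x^1,x^2,\dots$ with distinct initial points in $\mathbb T$. Let $\mathbf Q_{m,N}$ be the law of $(T^n\omega,(x^i_{n+j})_j)$, where $\omega$ has law $\mathbb P(\cdot\mid\Omega_0)$, and $i\in\{1,\dots,m\}$ and $n\in\{0,\dots,N-1\}$ are independent and uniform. By the ergodic theorem, the first marginal tends to $\mathbb P$ in total variation as $N\to\infty$. A subsequential limit $\mathbf Q_m$ is a stationary orbit carried by $\{x_0\in K^+\}$.

Let $U^-_{k,\omega}$ be the union of the open rational intervals whose $1/k$-neighbourhood $V$ satisfies
$$\operatorname{diam}F^{-n}_\omega(V)\le ke^{-n/k}\qquad\text{for all }n\ge0.$$
Then $U^-_\omega=\bigcup_kU^-_{k,\omega}$.

If $x^i_n\in U^-_{k,T^n\omega}$ and $\operatorname{dist}(x^i_n,x^j_n)<1/k$ on the circle, then $\operatorname{dist}(x^i_0,x^j_0)\le ke^{-n/k}$. For $i\ne j$ this is impossible once $n$ is large. So, for large $n$, at most $k$ of the points $x_n^1,\dots,x_n^m$ lie in $U^-_{k,T^n\omega}$. Consequently
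$$\mathbf Q_m(x_0\in U^-_k)\le k/m.$$
Any subsequential limit of $\mathbf Q_m$ as $m\to\infty$ has the required properties. ∎

*Proof of Theorem A.* Let $Y$ be the set of $\lambda\in J_0$ at which (S) fails. The conditions on the pair $(\lambda,\mathbf Q)$ in the conclusion of Lemma 5 are Borel. By the Jankov–von Neumann selection theorem [Kec, 18.1], after removing a null set from $Y$ we can choose a Borel family $(\mathbf Q_\lambda)_{\lambda\in Y}$ carried by $K^+\cap K^-$.

By Propositions 3(b) and 4, almost every point with $\Theta>0$ lies in $U^+\cup U^-$. This set has zero mass for our family. Thus $\mu_{\lambda,\omega}=\mu^0_{\lambda,\omega}$ for almost every $(\lambda,\omega)$.

Proposition 3(a) now gives jointly measurable densities $p_{\lambda,\omega}$ with $\mathbb E\int p_{\lambda,\omega}^2<\infty$, for almost every $\lambda\in Y$. Almost surely $x_0$ is not one of the countably many jump points of $f_{\lambda,\omega}$, so $x_1=f_{\lambda,\omega}(x_0)$. Stationarity gives (R). Countably many intervals $J_0$ cover $\Lambda$.

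Finally, suppose (S) and (R) both hold. Two independent points with density $p_\omega$ lie in the same component of $\mathbb T\setminus K_\omega$ with positive probability. On that event their distance tends to zero under iteration. But this distance is a stationary, almost surely positive sequence, which contradicts Poincaré recurrence. ∎

## 6. The densities do not vanish

The next lemma combines the isometry construction of Loewner–Pick interpolation theory [RR] with Privalov's boundary uniqueness argument [Koo, Ch. III].

**Lemma 6.** *Let $X$ be a standard probability space, $Z\subset\mathbb R$ a measurable set, and $\rho$ a nondecreasing function. Let $\lambda\mapsto P_\lambda$ be a measurable family of real functions in $L^2(X)$ with*
$$(\lambda'-\lambda)\langle P_\lambda,P_{\lambda'}\rangle=\rho(\lambda')-\rho(\lambda)\qquad(\lambda,\lambda'\in Z).\tag{8}$$
*Then $\|P_\lambda\|^2=\rho'(\lambda)$ for almost every $\lambda\in Z$. Moreover, there is a single set $\Sigma\subset X$ such that $\{P_\lambda\ne0\}=\Sigma$ up to a null set, for almost every $\lambda\in Z$.*

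*Proof.* For the first claim, apply Lusin's theorem to $\lambda\mapsto P_\lambda$ and let $\lambda'\to\lambda$ in (8).

By (8), the assignment
$$\bigl((\lambda+i)P_\lambda,\ \rho(\lambda)-i\bigr)\longmapsto\bigl((\lambda-i)P_\lambda,\ \rho(\lambda)+i\bigr)$$
preserves inner products in $L^2(X;\mathbb C)\oplus\mathbb C$. It therefore extends to a linear contraction. Its first component gives a contraction $A$ of $L^2(X;\mathbb C)$ and a vector $b$ with
$$(\lambda+i)AP_\lambda+(\rho(\lambda)-i)b=(\lambda-i)P_\lambda.$$
Put
$$\zeta=\frac{\lambda+i}{\lambda-i},\qquad q_\zeta=\frac{\lambda-i}{\rho(\lambda)-i}P_\lambda.$$
Then $|\zeta|=1$ and $(1-\zeta A)q_\zeta=b$.

The function $Q(w)=(1-wA)^{-1}b$ is analytic in the unit disc, and
$$Q(w)-q_\zeta=(w-\zeta)(1-wA)^{-1}Aq_\zeta.$$
As $w\to\zeta$ nontangentially, the operators $(w-\zeta)(1-wA)^{-1}$ stay bounded, and they tend to zero on the range of $1-\zeta A$. Since $A$ is a contraction, this range is dense unless $\bar\zeta$ is an eigenvalue of $A$. The unimodular eigenspaces of a contraction are mutually orthogonal, so there are only countably many such $\zeta$. For all others, $Q(w)\to q_\zeta$ nontangentially in norm.

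Let $\Sigma=\bigcup_{n\ge0}\{A^nb\ne0\}$. Then $Q$ vanishes off $\Sigma$, and hence so does almost every $q_\zeta$.

For the converse, let $S_\zeta$ be the interior of the convex hull of $\zeta$ and the disc $|w|\le1/2$. By Egorov's theorem, almost all our points $\zeta$ lie in a countable union of compact sets $K$ on each of which the convergence within $\overline{S_\zeta}$ is uniform.

For such a $K$, the set $D=\bigcup_{\zeta\in K}S_\zeta$ is a Jordan domain with rectifiable boundary. The function $Q$ extends continuously to $\overline D$, with values $q_\zeta$ on $K$. Let $\varphi$ be a Riemann map from the unit disc onto $D$. By the theorem of F. and M. Riesz, its boundary correspondence preserves null sets in both directions.

Since $Q\circ\varphi$ is bounded, its Taylor coefficients $c_n\in L^2(X)$ satisfy $\sum\|c_n\|^2<\infty$. For almost every $\xi\in X$, the scalar function $\sum c_n(\xi)z^n$ therefore lies in the Hardy space $H^2$. Comparing Fourier coefficients shows that its boundary value is $Q(\varphi(e^{it}))(\xi)$ for almost every $(t,\xi)$.

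If these scalar functions vanish identically for $\xi$ in a set $E$, then $1_EQ\equiv0$, so $E\cap\Sigma$ is null. A nonzero $H^2$ function has nonzero boundary values almost everywhere. Hence $q_\zeta(\xi)\ne0$ for almost every $(\zeta,\xi)\in K\times\Sigma$. ∎

*Proof of Theorem B.* Take the densities $p_{\lambda,\omega}$ from the proof of Theorem A, and use the notation of Lemma 1. Here
$$d_0-h=f_{T^{-1}\omega}(x'_{-1})-f_{T^{-1}\omega}(x_{-1}).$$
Almost surely neither $d_{-1}$ nor $d_0-h$ is an integer. By monotonicity they lie between the same consecutive integers. So $N_{-1}$ counts the integers in $(d_0-h,d_0)$, and Lemma 1 gives
$$\rho(\lambda')-\rho(\lambda)=\mathbb E\int_0^h\!\!\int_{\mathbb T}p_{\lambda,\omega}(x)\,p_{\lambda',\omega}(x+t)\,dx\,dt.$$
This is (8) for $P_\lambda(\omega,s,y)=p_{\lambda,\omega}(y+s\lambda)$ on $\Omega\times[0,1]\times\mathbb T$. Lemma 6 gives the formula for $\rho'$.

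Let $\chi_{\lambda,\omega}$ be the indicator of $\{p_{\lambda,\omega}>0\}$. For almost every pair $\lambda\ne\lambda'$, Lemma 6 also gives
$$\chi_{\lambda,\omega}(x)=\chi_{\lambda',\omega}\bigl(x+s(\lambda'-\lambda)\bigr)\quad\text{for almost every }(\omega,s,x).$$
The left side does not depend on $s$, so all nonconstant Fourier coefficients in $x$ vanish. Thus $\chi_{\lambda,\omega}=1$ almost everywhere.

A monotone circle map that carries one positive density to another has no jumps and no flat pieces. It is therefore a homeomorphism, and invariance reads
$$H_{T\omega}(f_{\lambda,\omega}(y))-H_{T\omega}(f_{\lambda,\omega}(x))=H_\omega(y)-H_\omega(x).\qquad∎$$

*Proof of the Corollary.* Part 1 follows from the conjugacy in Theorem B.

For part 2, suppose (R) holds almost everywhere. Then $\rho'=\mathbb E\int p^2\ge1$ almost everywhere, while $\int_0^1\rho'\le\rho(1)-\rho(0)=1$. So $p\equiv1$, and $f_\omega$ is a translation.

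For part 3, note that $K^+$ is nonempty, because $\operatorname{diam}F^n([0,1])\ge1$. Under (S) it is finite, and some forward orbit stays in it, as in Lemma 5. This yields a periodic orbit, so $\rho(\lambda)$ is rational. ∎

## 7. Proof of Theorem C

**Step 1: spikes as first passage times.** The quantity $L=G_I(t)+e^{\sigma t}(1-x(t))$ is constant between spikes. It increases by $e^{\sigma t}$ at a spike at time $t$. Thus
$$L_0=G_I(0)+1-x(0),\quad t_{k+1}=\inf\{t\ge0:G_I(t)\ge L_k\},\quad L_{k+1}=L_k+e^{\sigma t_{k+1}}.\tag{9}$$
In particular $L_k>G_I(0)+k$, and each finite $t_k$ is strictly decreasing in $x(0)$.

We have $G_I(t;\omega)=e^{\sigma t}G_I(0;\theta_t\omega)$. If $I>I_0$, ergodicity gives $\limsup_{t\to\infty}G_I(t)=\infty$, so firing never stops. If $I\le I_0$, then $G_I\le0$, so firing stops.

**Step 2: reduction to positive current.** Fix $b\in\mathbb Q$, and consider $I\in(b-\sigma,b)$ with $I>I_0$. These parameter intervals cover $(I_0,\infty)$. Write $G^*(t)=\sup_{s\le t}G(s)$. Define
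$$\tilde g(\omega)=\begin{cases}g(\omega)&\text{if }G_b(0)=G_b^*(0),\\ \sigma-b&\text{otherwise,}\end{cases}$$
and let $\tilde G_I$ be the corresponding integral.

The function $G_b^*$ is locally absolutely continuous. Almost everywhere, its derivative is $G_b'$ where $G_b=G_b^*$, and $0$ elsewhere. Hence $\tilde G_b=G_b^*$. This function is nondecreasing, so $\tilde g+b\ge\sigma$ and therefore $\tilde g+I>0$. Moreover,
$$G_I(t)\le\tilde G_I(t)=G_b^*(t)-\frac{b-I}{\sigma}e^{\sigma t}\le G_I^*(t).$$
So $G_I$ and $\tilde G_I$ have the same running maximum.

Choose $k_0$ with $G_I(0)+k_0-1>G_I^*(0)$. By (9), from time $t_{k_0}$ onwards, every spike train with $x(0)\in[0,1)$ is also a spike train for the input $\tilde g+I$. Note that $\tilde g$ does not depend on $I$.

**Step 3: a twist family.** With input $\tilde g+I>0$, the voltage stays in $[0,1)$. Adding the spike count to the voltage gives a continuous function $\xi$ satisfying
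$$\dot\xi=-\sigma(\xi-\lfloor\xi\rfloor)+\tilde g(\theta_t\omega)+I.$$
For solutions $\xi,\xi'$ with biases $I\le I'$, the difference $D=\xi'-\xi$ satisfies
$$\frac d{dt}(e^{\sigma t}D)=e^{\sigma t}\bigl(I'-I+\sigma(\lfloor\xi'\rfloor-\lfloor\xi\rfloor)\bigr).\tag{10}$$
The spike counts are right-continuous step functions. So if $D(t_0)\ge0$, the right side of (10) is nonnegative just after $t_0$. Thus $D(0)\ge0$ implies $D(t)\ge0$ for all $t\ge0$, and then
$$D(t)\ge e^{-\sigma t}D(0)+(I'-I)\frac{1-e^{-\sigma t}}\sigma.\tag{11}$$

Choose $\tau>0$ such that $\theta_\tau$ is ergodic; all but countably many $\tau$ qualify. Write $\phi^t_\omega$ for the time-$t$ map of $\xi$. By (11), the maps $\phi^\tau_\omega$ are strictly increasing and form a twist family in $\lambda=I(1-e^{-\sigma\tau})/\sigma$. Theorem A applies to this family.

**Step 4: (S) implies reliability.** Given $x(0)\in[0,1)$, let $\xi$ be the solution for $\tilde g+I$ with $\xi(t_{k_0})=k_0$. Choose $n_0$ so that $n_0\tau>t_{k_0}$ for all these initial voltages. The map $x(0)\mapsto\xi(n_0\tau)$ is bounded and strictly increasing.

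By (S), finitely many points therefore cut $[0,1)$ into intervals within each of which the differences $D(n\tau)$ tend to zero exponentially.

Take two such solutions, with $t'_k\le t_k$. On $[t'_k,t_k)$ we have $\lfloor\xi'\rfloor-\lfloor\xi\rfloor\ge1$. For large $k$, let $n\tau$ be the first multiple of $\tau$ after $t'_k+1$. Then (10) gives
$$D(n\tau)\ge\sigma e^{-\sigma(1+\tau)}\min(1,t_k-t'_k).$$
The firing rate is finite, so $t'_k$ grows at least linearly in $k$. Hence $t_k-t'_k\to0$ exponentially.

**Step 5: almost every bias satisfying (R) is neutral and is at least $I_1$.** By (11), $\phi^t_\omega$ pushes an $L^2$ density to an $L^2$ density, increasing the norm by at most a factor $e^{\sigma t/2}$. Replace the invariant measure $\mu_\omega$ given by (R) with
$$\frac1\tau\int_0^\tau(\phi^t_{\theta_{-t}\omega})_*\mu_{\theta_{-t}\omega}\,dt.$$
This gives densities $p_I\in L^2(\Omega\times\mathbb T)$ that are invariant under the whole flow.

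Take conditionally independent stationary solutions with densities $p_I$ and $p_{I'}$. Then $\dot D=I'-I-\sigma(x'-x)$, where $x,x'\in[0,1)$ are the voltages. Also $\mathbb E\dot D=r(I')-r(I)$.

Let $\psi_\delta$ be a smooth approximate identity on $\mathbb T$. The function $\psi_\delta-1$ has a periodic primitive, so stationarity gives $\mathbb E[(\psi_\delta(D)-1)\dot D]=0$. That is,
$$r(I')-r(I)=\mathbb E\iint\psi_\delta(x'-x)\bigl(I'-I-\sigma x'+\sigma x\bigr)p_I(x)p_{I'}(x')\,dx\,dx'.$$
Let $\delta\to0$. Both $p_I$ and $xp_I$ lie in $L^2$, so the two terms containing $\sigma$ cancel in the limit. We obtain
$$r(I')-r(I)=(I'-I)\langle p_I,p_{I'}\rangle.$$
By Lemma 6, for almost every such $I$ we have $r'(I)=\|p_I\|^2$, and $\{p_I>0\}$ equals a fixed set $\Sigma$.

Put $\chi(t,x)=1_\Sigma(\theta_t\omega,x)$. In the strip $0<x<1$, the dynamics is locally the flow of a linear differential equation. The maps $\phi^t_\omega$ are injective and preserve the densities. Hence $\chi$ is locally, almost everywhere, a function of the first integral of that equation. In the sense of distributions,
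$$\partial_t\chi+(\tilde g(\theta_t\omega)+I-\sigma x)\,\partial_x\chi=0.$$
Subtracting these equations for two values of $I$ gives $\partial_x\chi=0$. Thus $p_I>0$ almost everywhere.

Suppose that $\tilde G_I(t)<\tilde G_I(s)$ for some rational $s<t$. Every solution starting at time $s$ has $L>\tilde G_I(s)$, and so
$$1-x(t)\ge e^{-\sigma t}\bigl(\tilde G_I(s)-\tilde G_I(t)\bigr)>0.$$
The density at time $t$ would then vanish on an interval, which almost surely does not happen.

Hence $\tilde g+I\ge\sigma$ almost surely. Since $\sigma-b+I<\sigma$, this forces $\tilde g=g$ almost surely, and so $I\ge I_1$. Invariance of the densities under the increasing maps $\phi^t_\omega$ conserves phase differences, so $I$ is neutral. This proves parts 1 and 2.

**Step 6: a single pattern.** Under the hypothesis of part 3, both $G_0(0)$ and $\int_0^1g(\theta_t\omega)\,dt$ are essentially unbounded above and below. So $I_0=-\infty$ and $I_1=+\infty$, and almost every $I$ is reliable. Fix such an $I$, and write $G=G_I$.

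Call an open interval in $(0,1)$ a *basin* if the spike trains starting in it all converge to one another exponentially. Basins exist almost surely, and they depend only on the input at positive times. Let $\mathcal B$ be the event that one basin contains all the numbers
$$1+G(0)-G(s)-e^{\sigma s}\qquad(s\le0,\ G(s)>0).\tag{12}$$
The number (12) is the voltage at time $0$ of a solution whose last spike was at time $s$.

We claim that $\mathbb P(\mathcal B)>0$. Fix a countable subset of $C_c^\infty(-\infty,0)$ that is dense in $L^1((-\infty,0),e^{\sigma s}ds)$. Given an input, a point $v$ in a basin, and $\varepsilon>0$, we can add a function from this set so that
$$|G(s)-(v-1)e^{\sigma s}|<\varepsilon\qquad(s\le0).$$
The basins are unchanged. Now $G(s)>0$ implies $G(s)<\varepsilon$ and $e^{\sigma s}<\varepsilon/(1-v)$. So all the numbers (12) are within $2\varepsilon+\varepsilon/(1-v)$ of $v$, and for small $\varepsilon$ the modified input lies in $\mathcal B$.

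By countability, one fixed function moves a set of inputs of positive probability into $\mathcal B$. Quasi-invariance proves the claim.

By ergodicity, $\theta_t\omega\in\mathcal B$ for arbitrarily large $t$. By (9), every spike train has $G(t_k)>0$ for all large $k$. Any two solutions therefore lie in a common basin at some time. From then on their spikes converge exponentially, up to a fixed shift of index. This proves part 3. ∎
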